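\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\Hc}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Sobolev local well-posedness for the Triple Deck:\\ a sharp criterion for monotone data}
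\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unsteady Triple Deck model is known to be locally well-posed for tangentially analytic data. We prove that it is locally well-posed in Sobolev spaces, with no loss of derivatives, for monotone data of any size which satisfy a Penrose condition. The condition is sharp: a monotone datum which violates it is a limit of data for which no solution of the same regularity exists. In the Crocco variables the model becomes a kinetic equation coupled to a Benjamin-Ono equation. We recover the lost derivatives by velocity averaging in the first equation and by a normal form in the second.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Triple Deck describes a laminar boundary layer near a trailing edge, a small obstacle, or a point of separation \cite{Smith}. In contrast with Prandtl's theory, the pressure is not given. It is determined by the displacement of the layer, through a relation which costs two tangential derivatives. In this paper we determine for which monotone data the model is nevertheless well-posed at finite regularity.

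\subsection{Historical overview}

The Prandtl equations are well-posed in Sobolev spaces for data which are monotone in the normal variable \cite{OS,AWXY,MW}. Without monotonicity they are well-posed in the Gevrey class $2$ \cite{DGVP} and linearly ill-posed in Sobolev spaces \cite{GVD}.

Much less is known for the unsteady Triple Deck. Iyer and Vicol \cite{IV} proved local well-posedness for data which are real analytic in the tangential variable and have Gaussian decay in the normal variable. Dietert and G\'erard-Varet \cite{DGV} found monotone shear flows whose linearizations have growth rates proportional to the frequency. Thus analyticity cannot be removed for all data, nor for all monotone data. G\'erard-Varet, Iyer and Maekawa \cite{GIM} then proved that the linearization around a concave shear flow is well-posed in the Gevrey class $3/2$. The same exponent is known for the hydrostatic Navier-Stokes equations with convex data \cite{GIM,WW}. For the steady Triple Deck, see \cite{IM,DWWZ}. To our knowledge, the nonlinear unsteady problem has not been solved in any class larger than the analytic one, and for the linearization around a general concave shear flow no result beyond Gevrey $3/2$ is available.

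\subsection{Triple Deck equations}

On $\HH=\{(x,y): x\in\RR,\ y>0\}$ we consider
\begin{subequations}\label{TD}
\begin{align}
&\p_tu+u\p_xu+v\p_yu=-q+\p_y^2u,\qquad \p_xu+\p_yv=0,\label{TDa}\\
&u|_{y=0}=v|_{y=0}=0,\qquad u-y\to A(t,x)\ \text{ as } y\to\infty,\\
&q=\p_xp,\qquad p=|\p_x|A,
\end{align}
\end{subequations}
with $u-y\to0$ as $|x|\to\infty$ and $u|_{t=0}=u_0$. A regular solution satisfies $\p_y^2u|_{y=0}=q$. For this reason concavity cannot be the hypothesis of a nonlinear theorem. If $\p_y^2u\le0$ on $\HH$, then $p\in H^1(\RR)$ is monotone and hence zero. Then $A=\int_0^\infty(\p_yu-1)\ud y$ vanishes, while $\p_yu\ge1$, so that $u=y$.

\subsection{Main result and functional setting}

\subsubsection{Representation of the solution and Sobolev norms}

We assume that $\p_yu>0$ and use the Crocco variable $\eta=u(t,x,y)\in(0,\infty)$. Our unknown is the function $g(t,x,\eta)$ defined by
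\[
f=1+g=\frac1{\p_yu}.
\]
Primes denote $\eta$-derivatives, and $I[g]=\int_0^\eta g$. The velocity is recovered by inverting $y=\eta+I[g]$, and $A=-\int_0^\infty g\ud\eta$.

We write $L^2_n$ and $H^i_n$ for the spaces $L^2(\RR_+)$ and $H^i(\RR_+)$ with weight $\brak\eta^n$, and we set
\[
m(\eta)=\eta\brak\eta^2,\qquad \norm g_\W=\norm{mg}_{L^2(\RR_+)}.
\]
Mixed norms are listed in the order $t,x,\eta$. For instance $L^2_TH^\sigma\W=L^2(0,T;H^\sigma(\RR;\W))$. Fix an integer $s\ge7$, and let $X^s$ be the space with norm
\begin{equation}\label{Xs}
\norm g_{X^s}=\norm g_{H^s\W}+\norm A_{H^{s+1/2}}+\norm g_{H^{s-2}L^2_6}+\norm g_{H^{s-4}H^2_4}.
\end{equation}
The set of monotone compatible data is
\[
\M^s=\{g_0\in X^s:\ \inf f_0>0,\quad g_0'+q_0f_0^3=0\text{ at }\eta=0\}.
\]
The last condition says that $\p_y^2u_0=q_0$ on the wall. By the chain rule, $\M^s$ contains every $u_0$ which vanishes on the wall, satisfies this condition, and has $\inf\p_yu_0>0$ and $\brak y^6(\p_yu_0-1)\in H^{s+1}(\HH)$.

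A \emph{solution} on $[0,T]$ is a function $g\in L^\infty(0,T;X^s)$ with $\inf f>0$ and $g|_{t=0}=g_0$, such that the corresponding $u$ solves \eqref{TD}.

\subsubsection{The Penrose condition}

For $\Im c>0$ let
\begin{equation}\label{Phi}
\Phi(x,c)=-c\int_0^\infty\frac{\ud y}{(u_0(x,y)-c)^2}=-c\int_0^\infty\frac{f_0(x,\eta)}{(\eta-c)^2}\ud\eta .
\end{equation}
Up to sign, this is the function whose zeros produce the instabilities of \cite{DGV}. It extends continuously to $\Im c\ge0$ (see Section~\ref{sec:Phi}). In analogy with \cite{Penrose}, we call the datum \emph{stable} if
\[
\Phi(x,c)\ne0\qquad\text{for all } x\in\RR \text{ and } \Im c\ge0 .
\]
The stable data form an open subset of $\M^s$, and each of them satisfies $\inf|\Phi|>0$. For the Couette flow $u_0=y$ we have $\Phi=1$. Stable data far from it are given in Appendix~\ref{sec:app}.

\subsubsection{Main Theorem and overview of proof}

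\begin{theorem}[\bf Main Theorem]\label{thm:main}
Let $s\ge7$ be an integer.
\begin{enumerate}
\item[(a)] For every $K\ge1$ there exist $T,C>0$ with the following property. If $g_0\in\M^s$ satisfies
\[
\norm{g_0}_{X^s}\le K,\qquad f_0\ge1/K,\qquad|\Phi|\ge1/K,
\]
then \eqref{TD} has a unique solution on $[0,T]$. It belongs to $C([0,T];X^s)$, with norm at most $C$. Any two such solutions satisfy, for $t\le T$,
\begin{equation}\label{Lip}
\norm{(g^1-g^2)(t)}_{L^2\W}+\norm{(A^1-A^2)(t)}_{H^{1/2}}\le C\big(\norm{g^1_0-g^2_0}_{L^2\W}+\norm{A_0^1-A_0^2}_{H^{1/2}}\big).
\end{equation}
\item[(b)] If $g_0\in\M^s$ is not stable, then every neighborhood of $g_0$ in $\M^s$ contains a datum for which there is no solution on $[0,T]$, for any $T>0$.
\end{enumerate}
In particular, the stable data form exactly the interior, in $\M^s$, of the set of data which admit a local solution.
\end{theorem}

Part (a) replaces the analyticity and Gaussian decay of \cite{IV} by finitely many derivatives and polynomial decay, and part (b) shows that its hypothesis cannot be weakened within $\M^s$. The proof also improves the linear result of \cite{GIM} from Gevrey $3/2$ to Sobolev regularity (Corollary~\ref{cor:shear}). The theorem says nothing about non-monotone data, for which \cite{IV} remains the best result. Part (b) does not exclude solutions which are less regular than their data. We have not optimized $s$ or the weights.

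The proof of (a) rests on three observations. First, $g$ solves a kinetic equation with transport operator $\p_t+\eta\p_x$ and diffusion in $\eta$. Its moments in $\eta$ therefore gain half a derivative in $x$, and a pressure gradient which has half a derivative less than $g$ is an admissible force. This is a form of velocity averaging \cite{GLPS} and kinetic hypoellipticity \cite{Bouchut}. The no-slip condition creates a thin vorticity layer which would spoil these bounds in $L^2$, but it is harmless in $\W$ because $m(0)=0$. Weights which vanish at the wall serve a similar purpose in \cite{CLWZ}.

Second, suppose that $A$ is prescribed, so that $q$ is a Lagrange multiplier. With frozen coefficients, $q$ is obtained by dividing by a viscous dispersion function. At high frequency this function is governed either by $\Phi$ or by a primitive of the Airy function, and the latter has no zeros in the relevant half plane \cite{Wasow,Romanov}. The resulting estimate loses nothing, so the coefficients can be unfrozen. The combination of a pointwise Penrose condition with averaging is inspired by the work of Han-Kwan and Rousset \cite{HKR} on the Vlasov-Benney equation.

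Third, $A$ solves a Benjamin-Ono equation whose forcing is one derivative too rough for an energy estimate. The forcing is slow compared with the dispersion, and a normal form recovers this derivative. The splitting into a boundary layer equation and a Benjamin-Ono equation, and the use of a lift whose thickness is the inverse of the tangential frequency, are taken from \cite{IV}.

For (b), a zero of $\Phi$ makes one average of $g$ solve an elliptic equation in $(t,x)$. As in \cite{Metivier}, the existence of a solution then forces extra regularity on the datum.

\begin{remark}[Notation]
The constants implicit in $\les$ depend only on $K$ and $s$ in Section~\ref{sec:exist}, and only on the parameter $M$ of Lemma~\ref{lem:main} in Section~\ref{sec:lin}. Integrals without limits or differentials are taken over $\eta\in\RR_+$. Functions of $\eta$ are extended by zero when we take their Fourier transform. We often use Hardy's inequality $\norm h_{L^2_2}\les\norm{h'}_\W$, valid for $h$ vanishing at infinity.
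\end{remark}

\section{The kinetic-Benjamin-Ono splitting}

\subsection{Kinetic evolution for $g$}

Regard $y=\eta+I[g]$ as a function of $(t,x,\eta)$. Then
\[
\p_tu=-y_t/f,\qquad\p_xu=-y_x/f,\qquad\p_y^2u=-g'/f^3,\qquad v=I[y_x].
\]
Since $\eta y_x-I[y_x]=\p_xI[\eta g]$, multiplying \eqref{TDa} by $-f$ shows that \eqref{TD} is equivalent to
\begin{equation}\label{kin}
\p_tI[g]+\p_xI[\eta g]=f^{-2}g'+qf,\qquad A=-\int g,\qquad q=\p_x|\p_x|A .
\end{equation}
This is the integrated form of the kinetic equation
\begin{equation}\label{kin2}
g_t+\eta g_x=(f^{-2}g'+qf)',\qquad (f^{-2}g'+qf)|_{\eta=0}=0 .
\end{equation}
By \eqref{kin2}, every solution has $g_t\in L^\infty_TH^{s-4}L^2_4$. In particular the initial condition makes sense, and $u$ is a classical solution of \eqref{TD}.

\subsection{Benjamin-Ono evolution for $A$}

Letting $\eta\to\infty$ in \eqref{kin} gives
\begin{equation}\label{BO}
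A_t+q=j_x,\qquad j=\int\eta g .
\end{equation}
Since $q=\p_x|\p_x|A$ and $j+A^2/2=\int_0^\infty(u-y-A)\ud y$, this is the forced Benjamin-Ono equation of \cite{IV}.

\subsection{The Penrose function}\label{sec:Phi}

For a profile $F$ with $F-1\in H^2_4$, let $\Phi_F$ be given by \eqref{Phi} with $F$ in place of $f_0(x,\cdot)$. An integration by parts yields
\begin{equation}\label{Phi2}
\Phi_F(c)=F(0)+\int\frac{cF'}{c-\eta}=1+\int\frac{\eta F'}{c-\eta}=1-i\int_0^\infty e^{ic\sigma}\,\widehat{\eta F'}(\sigma)\ud\sigma .
\end{equation}
The function $\eta F'$ belongs to $H^1(\RR)$, so its Fourier transform is integrable. Hence $\Phi_F$ is continuous on $\{\Im c\ge0\}$, tends to $1$ at infinity, and satisfies $|\Phi_F-\Phi_{\tilde F}|\les\norm{F-\tilde F}_{H^2_4}$. For $g_0\in X^s$, the map $x\mapsto g_0(x,\cdot)\in H^2_4$ is continuous and vanishes at infinity. It follows that stability is an open condition, equivalent to $\inf|\Phi|>0$. Note also that $\Phi_F>0$ on $(-\infty,0]$ when $F>0$.

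For $M\ge1$ we let $\Pc_M$ be the set of real profiles with
\[
F\ge1/M,\qquad\norm{F-1}_{H^2_4}\le M,\qquad|\Phi_F|\ge1/M\ \text{ on }\{\Im c\ge0\}.
\]
We also use the Hilbert space $E$ of profiles with norm $\norm\Sigma_E^2=|\Sigma(0)|^2+\norm{\brak\eta^3\Sigma'}_{H^{3/4}(\RR_+)}^2$.

\section{The linear estimate and the proof of the Main Theorem}

We prove Theorem~\ref{thm:main} assuming one linear estimate, which is established in Section~\ref{sec:lin}.

\subsection{The linear estimate}

Given real coefficients $a(t,x,\eta)$ and $F(t,x,\eta)$, consider
\begin{equation}\label{lin}
\p_tI[g]+\p_xI[\eta g]=ag'+qF+\Hc+\Sigma,\qquad A=-\int g,\qquad q=\p_x|\p_x|A,
\end{equation}
and the norm
\[
\norm{(g,A)}_Z=\norm g_{L^\infty_TL^2\W}+\norm{g'}_{L^2_TL^2\W}+\norm A_{L^\infty_TH^{1/2}}+\norm j_{L^2_TH^{1/2}} .
\]
The identity $A=-\int g$ is required for almost every $t$. The initial values $g_0$ and $A_0$ are independent, since $\int g$ is not a bounded functional on $\W$.

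\begin{lemma}[\bf Main Linear Lemma]\label{lem:main}
For every $M\ge1$ there exist $\eps_0,T_0>0$ and $C_1\ge1$ such that the following holds for $T\le T_0$. Assume that
\[
\norm{F-1}_{L^\infty_TW^{2,\infty}H^2_4}+\norm{F_t}_{L^\infty_TL^\infty L^2_4}\le M,\qquad\norm{a-F_0^{-2}}_{L^\infty}\le\eps_0,
\]
where $F_0=F|_{t=0}$. Assume that $F_0(x,\cdot)\in\Pc_M$ for all $x$, and that $F_0(x,\cdot)-1$ has limits in $H^2_4$ as $x\to\pm\infty$.
\begin{enumerate}
\item[(i)] Let $\Sigma|_{\eta=\infty}=0$ and
\[
\Rc_0:=\norm{g_0}_{L^2\W}+\norm{A_0}_{H^{1/2}}+\norm\Hc_{L^2_TL^2\W}+\norm\Sigma_{L^2_TH^{-1/2}E}<\infty .
\]
Then \eqref{lin} has a unique solution $(g,A)\in C([0,T];L^2\W\times H^{1/2})$ with datum $(g_0,A_0)$ and finite $Z$ norm. It satisfies $\norm{(g,A)}_Z\le C_1\Rc_0$.
\item[(ii)] If $h,h'\in L^2_TL^2\W$, $\p_tI[h]+\p_xI[\eta h]=ah'$ and $I[h]|_{t=0}=0$, then $h=0$.
\end{enumerate}
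\end{lemma}

\subsection{Existence}\label{sec:exist}

We choose parameters $M_1,R,\eps,\beta,T$, in this order and depending only on $K$ and $s$. We write $o(1)$ for a quantity which tends to zero as $T\to0$ when the other parameters are fixed.

\medskip\noindent\emph{Step 1: the iteration.}
Let $a(x,\eta)$ be the mollification of $a_0=f_0^{-2}$ in $x$ at scale $\eps$, with a nonnegative kernel. Interpolation in \eqref{Xs} bounds $g_0$ and $a_0-1$ in $H^{s-3}H^1$, and so $\norm{a-a_0}_{H^{s-4}H^1}\les\eps$. Let $D=1+\beta^{-1}\p_x$ with $\beta\ge1$. Then $D^{-1}$ is a contraction on $L^2(\RR)$, and for $\sigma\le s$
\begin{gather}
D^\sigma(bw)=\sum_{i=0}^\sigma\binom\sigma i\beta^{-i}\p_x^ib\,D^{\sigma-i}w,\label{Leib}\\
\norm{D^\sigma(bw)}_{L^2_x}\les\norm b_{L^\infty_x}\norm{D^\sigma w}_{L^2_x}+\norm w_{L^\infty_x}\norm{D^\sigma b}_{L^2_x}.\label{Moser}
\end{gather}
The constant in \eqref{Moser} is independent of $\beta$, by scaling. Set
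\begin{align*}
N_0(g)&=\norm g_{L^\infty_TH^{s-4}H^2_4}+\norm{g_t}_{L^\infty_TH^{s-4}L^2_4}+\norm{g_t'}_{L^2_TH^{s-4}L^2_4},\\
N_1(g)&=\norm{D^sg}_{L^\infty_TL^2\W}+\norm{D^sg'}_{L^2_TL^2\W}+\norm{D^{s-2}g}_{L^\infty_TL^2L^2_6}+\norm{D^{s-2}g'}_{L^2_TL^2L^2_6}.
\end{align*}
Let $\mathcal B$ be the set of $\bar g$ with $\bar g|_{t=0}=g_0$, $N_0(\bar g)\le M_1$ and $N_1(\bar g)\le R$. To $\bar g\in\mathcal B$ we associate the solution $(g,A)$ of \eqref{lin} with datum $(g_0,A_0)$, coefficients $a$ and $F=\bar f=1+\bar g$, and sources
\[
\Sigma=0,\qquad\Hc=\bar\Hc:=(\bar f^{-2}-a)\bar g' .
\]
A fixed point of this map solves \eqref{kin}. Since $H^{s-4}\subset W^{2,\infty}$, Lemma~\ref{lem:main} applies with $M=M(K,M_1)$, once $\eps$ and $T$ are small.

The bound on $\bar g_t'$ gives $\bar g=g_0+o(1)$ in $L^\infty_TH^{s-4}H^1_4$. Hence, for small $T$, $\bar f^{-2}-a$ has norm $\les\eps$ in the algebra $L^\infty_TH^{s-4}H^1$. We take $\eps(M_1+R)\le1$. Using \eqref{Moser} at each $(t,\eta)$, together with $\norm{\bar g'}_{L^\infty}\les M_1$, we obtain for small $T$
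\begin{equation}\label{Hbar}
\begin{aligned}
\norm{D^s\bar\Hc}_{L^2_TL^2\W}+\norm{D^{s-2}\bar\Hc}_{L^2_TL^2L^2_6}&\les\eps R+o(1)\les1,\\
\norm{\bar\Hc_t}_{L^2_TH^{s-4}L^2_4}+\norm{\bar\Hc'}_{L^\infty_TH^{s-4}L^2_4}&\les\eps M_1+o(1)\les1 .
\end{aligned}
\end{equation}

\noindent\emph{Step 2: tangential regularity.}
By \eqref{Leib}, the triple $(\mathbf g,\mathbf A,\mathbf q)=D^s(g,A,q)$ should solve \eqref{lin} with
\[
\Sigma=\frac s\beta\,\bar g_xD^{-1}\mathbf q,\qquad
\Hc=D^s\bar\Hc+\sum_{i\ge1}\binom si\beta^{-i}\p_x^ia\,D^{-i}\mathbf g'+\sum_{i\ge2}\binom si\beta^{-i}\p_x^i\bar g\,D^{-i}\mathbf q .
\]
The first sum is bounded in $L^2_TL^2\W$ by $C_\eps\beta^{-1}\norm{(\mathbf g,\mathbf A)}_Z$. Next, $\norm{D^{-i}\mathbf q}_{H^{i-3/2}}\le C_\beta\norm{\mathbf A}_{H^{1/2}}$. Uniformly in time, $\bar g_x$ is bounded in $W^{1,\infty}E$, $\bar g_{xx}$ in $L^\infty\W$, and $\bar g$ in $H^s\W$. So $\Sigma$ and the second sum contribute $o(1)\norm{\mathbf A}_{L^\infty_TH^{1/2}}$ to $\Rc_0$. For $\beta$ large and $T$ small, a Neumann series based on Lemma~\ref{lem:main} solves this problem. Applying $D^{-s}$ to its solution and using uniqueness, we find
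\begin{equation}\label{top}
\norm{D^s(g,A)}_Z\les C_1 .
\end{equation}
Identity \eqref{BO} holds for \eqref{lin} as well. Thus $q$ is bounded in $L^\infty_TH^{s-2}$ and $q_t$ is bounded in $L^\infty_TH^{s-4}$, by constants independent of $T$.

\medskip\noindent\emph{Step 3: normal regularity.}
Consider the parabolic problem
\[
w_t+\eta w_x=(aw'+P+b)',\qquad(aw'+P+b)|_{\eta=0}=0,
\]
where $b=b(t,x)$. The standard energy method, with the trace inequality for the boundary term $bw|_{\eta=0}$, gives a solution which is continuous in time and satisfies, for $T\le1$ and $n\le6$,
\begin{equation}\label{par}
\norm w_{L^\infty_TL^2L^2_n}+\norm{w'}_{L^2_TL^2L^2_n}\les\norm{w_0}_{L^2L^2_n}+\norm P_{L^2_TL^2L^2_n}+\norm b_{L^2_TL^2}.
\end{equation}
By \eqref{Leib}, the same bound holds with $D^{s-2}$ applied to every function, if $\beta$ is large. It also holds with $H^{s-4}$ in place of $L^2$ in the variable $x$. This follows by induction on the number of derivatives, because $\norm{a-1}_{H^{s-4}H^1}\les1$.

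First take $P=q\bar g+\bar\Hc$, $b=q$ and $w_0=g_0$. By Lemma~\ref{lem:main}(ii) we have $w=g$. The terms containing $q$ are $o(1)$, so the last two terms of $N_1(g)$ are $\les1$. Next take
\[
P=q_t\bar g+q\bar g_t+\bar\Hc_t,\qquad b=q_t,\qquad w_0=-\eta\p_xg_0+\big(ag_0'+q_0f_0+\bar\Hc|_{t=0}\big)' ,
\]
so that $\norm{w_0}_{H^{s-4}L^2_4}\les1$. The last parenthesis vanishes at $\eta=0$, because $g_0\in\M^s$. Hence $g_0+\int_0^tw$ solves the same equation as $g$, and $w=g_t$ by Lemma~\ref{lem:main}(ii). By \eqref{Hbar} and \eqref{par}, the last two terms of $N_0(g)$ are $\les1$.

It follows that $g=g_0+o(1)$ in $L^\infty_TH^{s-4}H^1_4$. Interpolating with $H^{s-2}L^2_6$, the same is true in $L^\infty_TH^{s-3}L^2_5$. Also $q=q_0+o(1)$ in $L^\infty_TH^{s-4}$. Therefore each term on the right side of
\[
ag''=g_t+\eta g_x-q\bar g'-a'g'-\bar\Hc'
\]
is $\les1$ in $L^\infty_TH^{s-4}L^2_4$. We have shown that $N_0(g)\les1$ and $N_1(g)\les C_1$, with implicit constants independent of $M_1$ and $R$. We fix $M_1$, which determines $C_1$, and then $R$, so that $g\in\mathcal B$.

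\medskip\noindent\emph{Step 4: the fixed point.}
To see that $\mathcal B$ is not empty, take $\bar g=g_0$ and replace $\bar\Hc$ by $e^{-\eta\brak{\p_x}^2}b_0$, where
\[
b_0=(a_0-a)g_0'|_{\eta=0}=-(a_0-a)q_0f_0^3|_{\eta=0}\in H^{s-3}.
\]
This source obeys the final bounds in \eqref{Hbar} and has the correct trace at $\eta=0$. Steps 2 and 3 then produce an element of $\mathcal B$.

By weak compactness, $\mathcal B$ is complete for the distance $\norm{g^1-g^2}_{L^\infty_TL^2\W}+\norm{(g^1-g^2)'}_{L^2_TL^2\W}$. The difference of the images of $\bar g^1$ and $\bar g^2$ solves \eqref{lin} with $F=\bar f^1$, zero datum, and $\Hc=\bar\Hc^1-\bar\Hc^2+q^2(\bar g^1-\bar g^2)$, where the superscripts are labels. We have
\[
\norm\Hc_{L^2_TL^2\W}\les\eps\norm{(\bar g^1-\bar g^2)'}_{L^2_TL^2\W}+o(1)\norm{\bar g^1-\bar g^2}_{L^\infty_TL^2\W},
\]
so the map is a contraction for small $\eps$ and $T$. Its fixed point is a solution, bounded in $X^s$ by \eqref{top} and Step 3. Steps 2 and 3 give continuity in time of $g_t$ in $H^{s-4}L^2_4$, and of $g$ in the first three norms of \eqref{Xs}. Continuity in the fourth norm follows by solving \eqref{kin2} for $g''$.

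\subsection{Uniqueness and stability}

Let $g^1$ be the solution just constructed, and let $g^2$ be any solution, possibly with another datum. Then $g^1-g^2$ solves \eqref{lin} with
\[
a=(f^1)^{-2},\qquad F=f^1,\qquad\Sigma=0,\qquad\Hc=\big((f^1)^{-2}-(f^2)^{-2}\big)(g^2)'+q^2(g^1-g^2).
\]
At each time, $\norm\Hc_{L^2\W}\le C\norm{g^1-g^2}_{L^2\W}$. Lemma~\ref{lem:main} on the intervals $[0,t]$ and Gr\"onwall's inequality give uniqueness and \eqref{Lip}. This proves Theorem~\ref{thm:main}(a).

\subsection{Non-existence}

We now prove Theorem~\ref{thm:main}(b). Suppose that $\Phi(x_0,c)=0$. Adding to $g_0$ a small function $\alpha(x)\varphi(\eta)$, with $\alpha\in H^s$, $\varphi\in C_c^\infty(0,\infty)$ and $\int\varphi=0$, changes neither $A_0$ nor the traces on the wall. Such perturbations therefore stay in $\M^s$.

\medskip\noindent\emph{Step 1: we may assume that $\Im c>0$.}
If $c$ is real, then $c>0$. Choose real $\varphi_1,\varphi_2$ as above such that $\varphi_1'(c)\ne0$, $\varphi_2$ vanishes near $c$, and $\int\varphi_2(\eta-c)^{-2}\ne0$. By \eqref{Phi2}, adding $\varphi_1$ to the profile changes its Penrose function at $c$ by a non-real number, and adding $\varphi_2$ changes it by a nonzero real number. By continuity, for small $\epsilon>0$ there are real $t_1,t_2$, tending to zero with $\epsilon$, such that the Penrose function of $f_0(x_0,\cdot)+t_1\varphi_1+t_2\varphi_2$ vanishes at $c+i\epsilon$. We add this perturbation to $g_0$, multiplied by a bump function equal to $1$ at $x_0$.

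\medskip\noindent\emph{Step 2: a necessary condition for existence.}
Let $\Im c>0$, and suppose that a solution exists on $[0,T]$. In this step, constants may depend on the solution and on $c$, but not on the large integer $k$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
\[
\psi_k=-\frac1c+\chi(k^{1/2}\eta)\frac{\eta}{c(\eta-c)},\qquad B=\int g\psi_k,\qquad d=-\int f\psi_k' .
\]
Thus $\psi_k$ is constant near $0$ and equals $(\eta-c)^{-1}$ for $\eta\ge2k^{-1/2}$. Since $f^{-2}g'=(g/f)'$, testing \eqref{kin2} against $\psi_k$ gives
\begin{equation}\label{ell}
B_t+cB_x=A_x-\p_x\int\big((\eta-c)\psi_k-1\big)g+\int\frac gf\,\psi_k''+qd .
\end{equation}
Direct computation shows that, in $L^2(\RR_+)$,
\[
\Big\|\frac{\psi_k+1/c}m\Big\|\les1,\qquad\Big\|\frac{(\eta-c)\psi_k-1}m\Big\|\les k^{-1/4},\qquad\Big\|\frac{\psi_k'}m\Big\|\les k^{1/4},\qquad\Big\|\frac{\psi_k''}m\Big\|\les k^{3/4}.
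\]
Hence $\norm B_{H^s}\les1$ and $\norm{d_x}_{H^{s-1}}\les k^{1/4}$, uniformly in time. The functions $\psi_k'$ are bounded in $L^2\cap L^\infty$, so $|d_t|+|d_x|\les1$. Moreover $|d(0,x_0)|\les k^{-1/2}$, because $\Phi(x_0,c)=0$.

Fix a real $0\ne\vartheta\in C_c^\infty(1,2)$, and a cutoff $\zeta(t)$ equal to $1$ near $0$ and to $0$ near $T$. Let
\[
\vartheta_k=k^{1/4}\vartheta\big(k^{1/2}(x-x_0)\big),\qquad e_k=e^{-ik(x-ct)}\zeta(t)\vartheta_k(x).
\]
The modulus of the exponential is $e^{-kt\Im c}$, and $|d|\les k^{-1/2}+t$ on the support of $e_k$. Thus $\norm{e_k}_{L^1_TH^\sigma}\les k^{\sigma-1}$ for $0\le\sigma\le1$, and
\begin{equation}\label{ek}
\norm{(\p_t+c\p_x)e_k}_{L^1_TL^2}+\norm{\nabla_{t,x}(de_k)}_{L^1_TL^2}+\norm{de_k|_{t=0}}_{L^2}\les k^{-1/2}.
\end{equation}
Apply $\p_x^s$ to \eqref{ell} and integrate against $e_k$. The first three terms on the right contribute $O(k^{-1/2})$, $O(k^{-1/4})$ and $O(k^{-1/4})$. The commutator $[\p_x^s,d]q$ is $O(k^{1/4})$ in $L^\infty_TH^{-1/2}$, since $q\in L^\infty_TH^{s-3/2}$, and so it contributes $O(k^{-1/4})$. In the remaining term $d\,\p_x^sq$ we substitute $q=j_x-A_t$ and integrate by parts once. As $j,A\in L^\infty_TH^s$, this term is $O(k^{-1/2})$ by \eqref{ek}. Integrating by parts on the left and using \eqref{ek} again, we conclude that
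\begin{equation}\label{nec}
\sup_k k^{1/4}|\ell_k(g_0)|<\infty,\qquad\ell_k(g_0):=\iint\p_x^sg_0\,\psi_k(\eta)\,e^{-ikx}\vartheta_k(x)\ud\eta\ud x .
\end{equation}

\noindent\emph{Step 3: conclusion.}
Choose a real $\varphi$ as above with $\int\varphi/(\eta-c)\ne0$. Let $\alpha$ range over the Banach space $\{\alpha\in H^s:\alpha(x_0)=0\}$. All the data $g_0+\alpha\varphi$ satisfy $\Phi(x_0,c)=0$. The functions $\alpha_k=k^{-s}\cos(kx)\vartheta_k$ are bounded in this space, and $\ell_k(\alpha_k\varphi)$ has a nonzero limit. So the functionals $\alpha\mapsto k^{1/4}\ell_k(\alpha\varphi)$ are not uniformly bounded. By the Banach-Steinhaus theorem, \eqref{nec} fails for $g_0+\alpha\varphi$ when $\alpha$ lies in a residual set. For small $\alpha$ in this set there is no solution. \qed

\section{Proof of the Main Linear Lemma}\label{sec:lin}

We first treat frozen coefficients, then variable coefficients with $A$ prescribed, and finally the coupling with the Benjamin-Ono equation.

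\subsection{Resolvent estimates for frozen coefficients}\label{sec:frozen}

In this subsection and the next, $F\in\Pc_M$ and $a=F^{-2}$ depend only on $\eta$, and $\norm\cdot$ is the norm of $L^2(\RR_+)$. Note that $1\in\Pc_M$. For $\xi\in\RR$ and $\gamma=\Re\lambda\ge1$, set
\[
z=\lambda+i\xi\eta,\qquad L\psi=z\psi-(a\psi')',\qquad\kappa=\gamma+|\xi|^{2/3},\qquad\mu=\gamma+|\xi| .
\]
Then $\kappa\les\mu\le\kappa^{3/2}$. For $n\in\{1,2\}$ let $m_n=\eta\brak\eta^n$ and $\omega=(\eta^2+\delta^2)^{1/2}\brak\eta^n$, where $\delta=N\kappa^{-1/2}$. The constant $N=N(M)$ is fixed in the next proof, and we take $\gamma$ so large that $\delta\le1$.

\begin{lemma}\label{lem:Neu}
Let $S\in L^2$ have compact support, and let $\psi$ be the decaying solution of $L\psi=S$, $\psi'(0)=0$. Then
\begin{equation}\label{Neu}
\kappa\norm\psi+\kappa^{1/2}\norm{\psi'}+\norm{\psi''}+\norm{z\psi}\les\norm S .
\end{equation}
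The same bound holds with each function divided by $\omega$.
\end{lemma}

\begin{proof}
The solution decays exponentially. Testing against $\bar\psi$ and $\overline{z\psi}$ and taking real parts gives
\[
\gamma\norm\psi^2+\norm{\psi'}^2\les\norm S\norm\psi,\qquad\norm{z\psi}^2\les\norm S^2+|\xi|\norm\psi\norm{\psi'} .
\]
If $\xi\ne0$, then $|z|\ge|\xi|^{2/3}$ outside an interval of length $2|\xi|^{-1/3}$. Comparing $\psi$ on this interval and on the adjacent one to its right, we see that $\varrho=|\xi|^{2/3}\norm\psi$ satisfies
\[
\varrho\les|\xi|^{1/3}\norm{\psi'}+\norm{z\psi}\les\norm S^{1/2}\varrho^{1/2}+\norm S+\norm S^{1/4}\varrho^{3/4}.
\]
Thus $\varrho\les\norm S$, and \eqref{Neu} follows, with $\psi''$ estimated from the equation. The function $\tilde\psi=\psi/\omega$ satisfies $\tilde\psi'(0)=0$ and
\[
|L\tilde\psi-S/\omega|\les\delta^{-1}|\tilde\psi'|+\delta^{-2}|\tilde\psi| .
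\]
For large $N$, these errors are absorbed by the left side of \eqref{Neu}.
\end{proof}

The next lemma provides an approximate division by $z$. It is the source of all the averaging effects below.

\begin{lemma}\label{lem:div}
If $\norm\phi_{H^{3/4}(\RR_+)}\le1$, then $\phi=z\Xi+e$ with $\Xi\in H^1_0(\RR_+)$ and
\[
\norm{\Xi'}+\kappa^{1/2}\norm\Xi+\kappa^{-1/2}\norm e\les\mu^{-1/2}.
\]
Moreover, $|\int\varphi\,\Xi|\les\mu^{-1}\norm\varphi_{H^{3/4}(\RR_+)}$ whenever $\varphi(0)=0$.
\end{lemma}

\begin{proof}
Extend $\phi$ to $\RR$, mollify it at scale $\kappa^{-1/2}$, and multiply by $1-e^{-\kappa^{1/2}|\eta|}$. The result $\tilde\phi$ is bounded in $L^2(\RR)$, its Fourier transform is bounded in $L^1$, and
\[
\norm{\phi-\tilde\phi}\les\kappa^{-1/4},\qquad\norm{\tilde\phi'}\les\kappa^{1/4}.
\]
Let $b=z+|\xi|^{2/3}$, $\Xi=\tilde\phi/b$ and $e=\phi-\tilde\phi+|\xi|^{2/3}\Xi$. Since $\Re b=\kappa$,
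\[
\norm\Xi\les\min\big(\kappa^{-1},(|\xi|\kappa)^{-1/2}\big)\les(\kappa\mu)^{-1/2},\qquad\norm{\Xi'}\les\kappa^{-3/4}+|\xi|^{1/2}\kappa^{-3/2}\les\mu^{-1/2}.
\]
The bound on $e$ follows. Finally, writing $1/b=\int_0^\infty e^{-bt}\ud t$, we get
\[
\Big|\int\varphi\,\Xi\Big|\le\int_0^\infty e^{-\gamma t}\,\big|\widehat{\varphi\tilde\phi}(\xi t)\big|\ud t\le\min\Big(\gamma^{-1}\norm{\widehat{\varphi\tilde\phi}}_{L^\infty},\,|\xi|^{-1}\norm{\widehat{\varphi\tilde\phi}}_{L^1}\Big).
\]
Both norms are $\les\norm\varphi_{H^{3/4}}$, because the extension of $\varphi$ by zero belongs to $H^{3/4}(\RR)$.
\end{proof}

We turn to the resolvent equation
\begin{equation}\label{res}
I[zh]=ah'+\Hc+\Sigma+I[G].
\end{equation}
Let $\norm\cdot_*$ be the norm dual to $H^{3/4}(\RR_+)$, and define
\begin{align*}
|h|_n&=\norm{m_nh'}+\norm{\brak{\kappa^{1/2}\eta}\brak\eta^nh}+\mu^{1/2}\norm{m_nh}_*,\\
\N_n&=\norm{m_n\Hc}+\mu^{-1/2}\norm\Sigma_E+\gamma^{-1/2}\norm G_{L^2_{n+1}} .
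\end{align*}
Since $\eta^{i-1}\brak\eta^{-n}\in H^1$ for $1\le i\le n$, we have
\begin{equation}\label{mom}
\kappa^{1/4}\Big|\int h\Big|+\mu^{1/2}\Big|\int\eta^ih\Big|\les|h|_n,\qquad1\le i\le n .
\end{equation}

\begin{lemma}\label{lem:res}
For large $\gamma$, equation \eqref{res} has a unique solution with $m_nh,m_nh'\in L^2$. It satisfies $|h|_n\les\N_n$.
\end{lemma}

\begin{proof}
Let $h$ be such a solution. By Hardy's inequality $h\in L^2_n$, and $h=o(\eta^{-1/2})$ at $0$. Multiplying \eqref{res} by $\psi'$, with $\psi$ as in Lemma~\ref{lem:Neu}, gives
\[
\int hS=-\int\Hc\psi'+\int G\psi+\Sigma(0)\psi(0)+\int\Sigma'\psi .
\]
Normalize $\norm{S/\omega}=1$. Hardy's inequality on $(0,\delta)$ and the trace inequality yield
\[
\norm{\psi'/m_n}\les\norm{\psi'/\omega}+\delta\norm{\psi''/\omega}\les\kappa^{-1/2},\qquad|\psi(0)|\les\delta\kappa^{-3/4}\les(\kappa\mu)^{-1/2}.
\]
The function $\omega\brak\eta^{-n-1}$ is uniformly Lipschitz and bounded, so $\norm{\omega\Sigma'}_{H^{3/4}}\les\norm\Sigma_E$. Writing $\omega\Sigma'=z\Xi+e$ as in Lemma~\ref{lem:div}, we get
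\[
\Big|\int\Sigma'\psi\Big|\le\norm\Xi\norm{z\psi/\omega}+\norm e\norm{\psi/\omega}\les(\kappa\mu)^{-1/2}\norm\Sigma_E .
\]
Also $|\int G\psi|\les\kappa^{-1}\norm{\omega G}$. By duality $\kappa^{1/2}\norm{\omega h}\les\N_n$, which bounds the second term of $|h|_n$.

On $\RR_+$ we have $zh=(ah'+\Hc)'+\Sigma'+G$. For $\phi=z\Xi+e$ as in Lemma~\ref{lem:div}, it follows that
\[
\int\phi\,m_nh=-\int(m_n\Xi)'(ah'+\Hc)+\int m_n\Xi\,(\Sigma'+G)+\int e\,m_nh .
\]
Here $\norm{(m_n\Xi)'/m_n}\les\norm{\Xi'}$ by Hardy's inequality, and $m_n\Sigma'$ vanishes at $0$. Lemma~\ref{lem:div} therefore gives
\[
\mu^{1/2}\norm{m_nh}_*\les\norm{m_nh'}+\N_n .
\]
Finally, test the equation against $m_n^2\bar h$, with a cutoff at large $\eta$ which is then removed. The real part gives
\[
\norm{m_nh'}^2\les\norm{\brak\eta^nh}^2+\norm{m_n\Hc}^2+\norm{m_nG}\norm{m_nh}+\norm\Sigma_E\norm{m_nh}_*\les\N_n^2+\N_n\norm{m_nh'} .
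\]
This proves the estimate, and uniqueness. For $\Hc\in C_c^\infty$, the Lax-Milgram theorem and a weighted energy estimate give a solution with $h,h'\in L^2_{n+1}$. The general case follows by density.
\end{proof}

Letting $\eta\to\infty$ in \eqref{res}, we also find
\begin{equation}\label{mass}
\lambda\int h+i\xi\int\eta h=\Sigma(\infty)+\int G .
\end{equation}

\subsection{The viscous dispersion function}

Let $h_F$ be the solution of \eqref{res} with $\Sigma=F$ and $\Hc=G=0$, and set
\[
\Delta(\lambda,\xi)=\big(\lambda+|\xi|^{2/3}\big)\int h_F .
\]
We use the following classical fact \cite{Wasow}, \cite[Lemma 2]{Romanov}; see also \cite[Lemma 8.1]{CLWZ}:
\begin{equation}\label{Airy}
\int_0^\infty\mathrm{Ai}\big(e^{i\pi/6}(w+\sigma)\big)\ud\sigma\ne0\qquad\text{whenever }\Im w\le0 .
\end{equation}

\begin{lemma}\label{lem:disp}
There exists $\gamma_0(M)$ such that $|\Delta|\gtrsim1$ for all $F\in\Pc_M$, $\xi\in\RR$ and $\Re\lambda\ge\gamma_0$.
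\end{lemma}

\begin{proof}
Otherwise $\Delta\to0$ along a sequence $(F,\lambda,\xi)$ with $\gamma\to\infty$. By conjugation we may assume that $\xi\ge0$. We pass to subsequences freely, and we write $h=h_F$. By \eqref{mass},
\[
\Delta=1-i\xi\int\eta h+\xi^{2/3}\int h .
\]
If $\xi$ is bounded, then $\Delta\to1$ by Lemma~\ref{lem:res} and \eqref{mom}. Hence $\xi\to\infty$.

Let $\sigma=\xi^{1/3}\eta$ and $\tilde\lambda=\xi^{-2/3}\lambda$. Lemma~\ref{lem:res} gives $\norm{\brak\sigma h}+\norm{\eta h'}\les\xi^{-1/2}$. The unweighted energy estimate gives $\norm{h'}^2\les|h(0)|+\norm h$, and $|h(0)|^2\le2\norm h\norm{h'}$. Consequently
\begin{equation}\label{hF}
\norm{\brak\sigma h}\les\xi^{-1/2},\qquad\norm{\brak\sigma h'}\les\xi^{-1/6},\qquad|h(0)|\les\xi^{-1/3}.
\end{equation}

\emph{Case 1: $\tilde\lambda\to\lambda_*\in\mathbb C$.} By \eqref{hF}, the functions $w(\sigma)=\xi^{1/3}h(\eta)$ are bounded in $H^1\cap L^2_1$. They solve
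\[
(\tilde\lambda+i\sigma)w-\p_\sigma(a\p_\sigma w)=\xi^{-1/3}F',\qquad a\p_\sigma w|_{\sigma=0}=-F(0).
\]
Let $a_*>0$ be the limit of $a(0)$. A weak limit $w_*$ solves $(\lambda_*+i\sigma)w_*=a_*\p_\sigma^2w_*$, and $\p_\sigma w_*(0)\ne0$. It is therefore a nonzero multiple of $\mathrm{Ai}(e^{i\pi/6}a_*^{-1/3}(\sigma-i\lambda_*))$. The bound in $L^2_1$ implies that
\[
\Delta=(\tilde\lambda+1)\int_0^\infty w\ud\sigma\longrightarrow(\lambda_*+1)\int_0^\infty w_*\ud\sigma .
\]
Since $\Re\lambda_*\ge0$, this limit is nonzero by \eqref{Airy}, a contradiction.

\emph{Case 2: $|\tilde\lambda|\to\infty$.} Let $\eta_c=\max(0,-\Im\lambda/\xi)$ and $a_c=a(\eta_c)$, so that $|a-a_c|\les|z|/\xi$. The function
\[
\Theta(\eta)=\int_0^\infty e^{-zt-a_c\xi^2t^3/3}\ud t
\]
solves $z\Theta-a_c\Theta''=1$. Integrations by parts in $t$ show that $|\Theta'|\les\xi(\xi^{2/3}+|z|)^{-2}$ and $\lambda\Theta(0)\to1$. Testing the equation for $h$ against $\Theta$ gives
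\[
\int h=F(0)\Theta(0)+\int F'\Theta+a_ch(0)\Theta'(0)-\int(a-a_c)h'\Theta' .
\]
By \eqref{hF}, $|\lambda h(0)\Theta'(0)|\les|\tilde\lambda|^{-1}$. Since $\brak\sigma^{-1}\brak{\tilde\lambda+i\sigma}^{-1}\les|\tilde\lambda|^{-1}(\brak\sigma^{-1}+\brak{\tilde\lambda+i\sigma}^{-1})$, we also have
\[
\Big|\lambda\int(a-a_c)h'\Theta'\Big|\les|\tilde\lambda|\,\norm{\brak\sigma h'}\,\norm{\brak\sigma^{-1}\brak{\tilde\lambda+i\sigma}^{-1}}_{L^2_\eta}\les\xi^{-1/3}.
\]
For the main term we substitute $\tau=\xi t$ and integrate by parts:
\[
\lambda\int F'\Theta=\widehat{F'}(0)+\int_0^\infty e^{-\lambda\tau/\xi}\,\p_\tau\big(e^{-a_c\tau^3/(3\xi)}\widehat{F'}(\tau)\big)\ud\tau .
\]
With $a_c$ replaced by $0$, the right side equals $\Phi_F(i\lambda/\xi)-F(0)$, by \eqref{Phi2}. Since $|\widehat{F'}|\les\brak\tau^{-1}$ and $\norm{\brak\tau\p_\tau\widehat{F'}}_{L^2}\les1$, this replacement makes an error $O(\xi^{-1/6})$. Thus $\lambda\int h-\Phi_F(i\lambda/\xi)\to0$. As $\Delta=(1+\tilde\lambda^{-1})\lambda\int h$ and $|\Phi_F|\ge1/M$, we again reach a contradiction.
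\end{proof}

Let $h^0$ solve \eqref{res}. If $\Sigma$ is replaced by $\Sigma+qF$ with $q\in\mathbb C$, the solution becomes $h=h^0+qh_F$. It has zero mean exactly when
\begin{equation}\label{qform}
q=-\Delta^{-1}\big(\lambda+|\xi|^{2/3}\big)\int h^0 .
\end{equation}
We express $\lambda\int h^0$ by \eqref{mass}, and use \eqref{mom} and $|\xi|^{2/3}\kappa^{-1/4}\le\mu^{1/2}$. For the zero mean solution this gives
\begin{equation}\label{frozen}
\mu^{-1/2}|q|+|h|_n\les\N_n .
\end{equation}

\subsection{The problem with zero displacement}

Now let $a$ and $F$ be as in Lemma~\ref{lem:main}, extended by $F_0^{-2}$ and $F_0$ for $t\notin[0,T]$. Interpolation between $L^2_4$ and $H^2_4$ gives $\norm{F-F_0}_{L^\infty L^\infty E}\les T^{1/8}\le\eps_0$, if $T_0\le\eps_0^8$. Consider, for $t\in\RR$,
\begin{equation}\label{zero}
\p_tI[h]+\p_xI[\eta h]=ah'+qF+\Hc+\Sigma+I[G],
\end{equation}
where $q(t,x)$ is an unknown. In this subsection $\norm\cdot$ is the norm of $L^2(e^{-2\gamma t}\ud t\ud x\ud\eta)$. Take the Fourier transform in $x$ and the Laplace transform in $t$ on $\Re\lambda=\gamma$. We denote by $\norm h_Y$, $\norm q_Q$ and $\N$ the norms in $L^2(\ud\Im\lambda\ud\xi)$ of $|\hat h|_2$, $\mu^{-1/2}\hat q$ and $\N_2$. Since $\kappa$ and $\mu$ do not depend on $\Im\lambda$, these are weighted $L^2$ norms in time.

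\begin{lemma}\label{lem:var}
Let $\eps_0$ be small and $\gamma\ge\gamma_1(M,\eps_0)$. Suppose that \eqref{zero} holds, that $\norm{mh}$, $\norm{mh'}$, $\norm q_Q$ and $\N$ are finite, and that either $q=0$ or $\int h=0$. Then $h$ is continuous in time with values in $L^2\W$, and
\begin{equation}\label{var}
\sup_te^{-\gamma t}\norm{h(t)}_{L^2\W}+\norm h_Y+\norm q_Q\les\N ,
\end{equation}
with a constant independent of $\gamma$ and $\eps_0$. If the sources vanish for $t<0$, there exists a solution with $\int h=0$ which vanishes for $t<0$.
\end{lemma}

\begin{proof}
Let $\chi_i(x)=\chi(x/\eps_0-i)$, $i\in\mathbb Z$, with $\chi\in C_c^\infty$ and $\sum\chi_i^2=1$. For $\gamma\ge1/\eps_0$ we have
\begin{equation}\label{loc}
\sum_i\norm{\chi_iw}_Q^2\approx\norm w_Q^2,\qquad\norm{bw}_Q\les\big(\norm b_{L^\infty}+\gamma^{-1}\norm{b_x}_{L^\infty}\big)\norm w_Q ,
\end{equation}
also when $b$ or $w$ takes values in $E$. Indeed, with the weight $\mu^\sigma$ in place of $\mu^{-1/2}$, the maps $w\mapsto(\chi_iw)_i$ and $w\mapsto bw$ and their adjoints obey these upper bounds for $\sigma=0,1$. Duality, interpolation and the identity $w=\sum\chi_i(\chi_iw)$ give \eqref{loc}.

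\emph{Step 1: the weighted estimate.} Apply Lemma~\ref{lem:res} with the constant profile $1$, including $(a-1)h'$ in $\Hc$ and $qF$ in $\Sigma$. This gives
\begin{equation}\label{Ybd}
\norm h_Y\les\norm{mh'}+\norm q_Q+\N .
\end{equation}
Differentiate \eqref{zero} in $\eta$ and test against $e^{-2\gamma t}m^2h$. This is legitimate, and gives continuity in time, because for almost every $\xi$ the function $e^{i\xi\eta t}m\hat h$ is locally in $L^2_tH^1_0\cap H^1_tH^{-1}$. The terms $m(qF+\Sigma)'$ are paired with the $\norm\cdot_*$ part of the $Y$ norm. We obtain
\begin{equation}\label{energy}
\sup_te^{-2\gamma t}\norm{h(t)}_{L^2\W}^2+\gamma\norm{mh}^2+\norm{mh'}^2\les\norm{\brak\eta^2h}^2+\N^2+(\N+\norm q_Q)\norm h_Y .
\end{equation}
Since $\brak\eta^2\les1+m$, for large $\gamma$ the bounds \eqref{Ybd} and \eqref{energy} show that the left side of \eqref{var} is $\les\norm h+\norm q_Q+\N$.

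\emph{Step 2: localization.} Let $F_i=F_0(i\eps_0,\cdot)\in\Pc_M$ and $a_i=F_i^{-2}$. The pair $(\chi_ih,\chi_iq)$ solves \eqref{zero} with the coefficients $a_i,F_i$ and the sources
\[
\Hc_i=\chi_i\Hc+(a-a_i)\chi_ih',\qquad\Sigma_i=\chi_i\Sigma+(F-F_i)\chi_iq,\qquad G_i=\chi_iG+\eta h\,\p_x\chi_i .
\]
We apply Lemma~\ref{lem:res} if $q=0$, and \eqref{frozen} if $\int h=0$. In both cases we take $n=1$, which accommodates the factor $\eta$ in $G_i$. On the support of $\chi_i$ we have $|a-a_i|\les\eps_0$. There $F-F_i$ agrees with an $E$-valued function of size $\les\eps_0$ whose Lipschitz constant in $x$ is $\les1$. Also $\norm{mh}\le\gamma^{-1/2}\norm h_Y$. Summing the squares over $i$ by \eqref{loc}, we get
\[
\norm h+\norm q_Q\les\N+\big(\eps_0+\gamma^{-1}\eps_0^{-1}\big)\big(\norm h_Y+\norm q_Q\big).
\]
Together with Step 1, this proves \eqref{var} for small $\eps_0$ and $\gamma\ge\eps_0^{-2}$ large.

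\emph{Step 3: existence.} For coefficients which depend only on $\eta$, the solution is given by \eqref{qform}. It vanishes for $t<0$ by the Paley-Wiener theorem, since it is holomorphic in $\lambda$ and our bounds are polynomial in $\Re\lambda$. By \eqref{var}, \eqref{loc} and a Neumann series, solvability persists when $a$ and $F$ are changed by at most some $c(M)>0$ in $L^\infty$ and $L^\infty L^\infty E$, provided that the Lipschitz constants in $x$ stay bounded and $\gamma$ is large.

Let $x_R=\max(-R,\min(x,R))$, and consider the profiles $F_0(\theta x_R,\cdot)$, $0\le\theta\le1$, together with their inverse squares. Steps 1 and 2 apply to them uniformly, since they use only the Lipschitz bound in $x$ and membership in $\Pc_M$. The problem is solvable for $\theta=0$, and hence for $\theta=1$. For large $R$, the coefficients at $\theta=1$ are within $O(\eps_0)$ of $(a,F)$, and one more step concludes the proof.
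\end{proof}

Lemma~\ref{lem:var} also gives uniqueness on $[0,T]$, both when $q=0$ and when $\int h=0$. Indeed, extend a solution with zero sources and $I[h]|_{t=0}=0$ by zero for $t<0$. Multiply it by a cutoff $\zeta(t)$ equal to $1$ for $t\le T'$ and to $0$ near $T$, where $T'<T$. This creates only the source $G=\dot\zeta h$, so \eqref{var} gives $\norm{\zeta h}\le Ce^{-\gamma T'}$. Letting $\gamma\to\infty$ shows that $h=0$ on $[0,T']$. In particular, Lemma~\ref{lem:main}(ii) is proved. From now on $\eps_0$ and $\gamma$ are fixed.

\begin{lemma}\label{lem:data}
For $h_0\in L^2\W$, equation \eqref{zero} has a unique solution on $[0,T]$ with $\int h=0$ and $h|_{t=0}=h_0$. It is continuous with values in $L^2\W$, and
\begin{multline*}
\norm h_{L^\infty_TL^2\W}+\norm{h'}_{L^2_TL^2\W}+\sum_{i=1,2}\Big\|\int\eta^ih\Big\|_{L^2_TH^{1/2}}+\norm q_{L^2_TH^{-1/2}}\\
\les\norm{h_0}_{L^2\W}+\norm\Hc_{L^2_TL^2\W}+\norm\Sigma_{L^2_TH^{-1/2}E}+\norm G_{L^2_TL^2L^2_3}.
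\end{multline*}
\end{lemma}

\begin{proof}
It suffices to construct a solution $(h^\flat,q^\flat)$ when $a=F=1$ and there are no sources. The general case then follows from Lemma~\ref{lem:var} and \eqref{mom}, with the additional sources $(a-1)(h^\flat)'$ and $q^\flat(F-1)$. Since the mean is unbounded on $\W$, we may assume by density that $h_0\in C_c^\infty(\HH)$ and $\int h_0=0$.

Let $h^+$ solve $h_t+\eta h_x=h''$ for $t>0$, with $h'|_{\eta=0}=0$ and datum $h_0$. We claim that $\norm{h^+}\les\norm{h_0}_{L^2\W}$. Fix $\xi$ and a test function $S(t,\eta)$ supported in $t>0$. Let $\psi$ solve
\[
(-\p_t+\gamma+i\xi\eta)\psi-\psi''=S,\qquad\psi'|_{\eta=0}=0,\qquad t\in\RR .
\]
By \eqref{Neu} and Plancherel's theorem in $t$, the functions $\kappa\psi$, $\kappa^{1/2}\psi'$ and $\psi''$ are bounded by $S$ in $L^2_{t,\eta}$. Testing against $-\bar\psi''$ on $t>0$ gives
\[
\norm{\psi'|_{t=0}}_{L^2_\eta}^2\les\norm S_{L^2_{t,\eta}}\norm{\psi''}_{L^2_{t,\eta}}+|\xi|\norm\psi_{L^2_{t,\eta}}\norm{\psi'}_{L^2_{t,\eta}}\les\norm S_{L^2_{t,\eta}}^2 .
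\]
On the other hand, since $h_0$ has zero mean,
\[
\iint e^{-\gamma t}\hat h^+S\ud t\ud\eta=\int\hat h_0\,\psi|_{t=0}=\int\Big(\int_\eta^\infty\hat h_0\Big)\psi'|_{t=0}.
\]
The claim follows from Hardy's inequality. The energy estimate \eqref{energy}, with the initial term included, then bounds $\norm{mh^+}$, $\norm{m(h^+)'}$ and $\sup_te^{-\gamma t}\norm{h^+}_{L^2\W}$ by $C\norm{h_0}_{L^2\W}$.

In the same way, solve $h_t+\eta h_x=-h''$ backward on $(-1,0)$ from $h_0$. Glue the two solutions, and multiply by a cutoff which vanishes for $t\le-1$. The result solves \eqref{zero} on $\RR$ with $a=1$, $q=0$ and $\N\les\norm{h_0}_{L^2\W}$. Hence its $Y$ norm obeys the same bound, and so does that of $h^+{\bf 1}_{t>0}$.

Let $\rho={\bf 1}_{t>0}\int h^+$. As $\int h_0=0$, we have $\rho_t=-{\bf 1}_{t>0}\p_x\int\eta h^+$. By \eqref{mom} and Lemma~\ref{lem:disp}, the formula $\hat q^\flat=-\Delta^{-1}(\lambda+|\xi|^{2/3})\hat\rho$ defines a function $q^\flat$ which vanishes for $t<0$ and satisfies $\norm{q^\flat}_Q\les\norm{h_0}_{L^2\W}$. We obtain $h^\flat$ by adding to $h^+$ the function whose transform is $\hat q^\flat h_F$, with $F=1$. This correction vanishes for $t\le0$, has mean $-\rho$, and is estimated by \eqref{var}.
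\end{proof}

\subsection{The coupling with the Benjamin-Ono equation}

We now prove Lemma~\ref{lem:main}(i) by a fixed point argument for $A$. We work in the affine space of functions with $A|_{t=0}=A_0$ and
\[
\norm A_{\mathcal A}=\norm A_{L^2_TH^{1/2}}+\norm{A_t}_{L^2_TH^{-3/2}}<\infty .
\]
Set $\Rc=\Rc_0+\norm A_{\mathcal A}$. Note that $\norm A_{L^\infty_TH^{-1/2}}\les\Rc$.

\subsubsection{The lift}

Given $A$, we solve the first two equations of \eqref{lin} for $(g,q)$, leaving aside the relation $q=\p_x|\p_x|A$. Let $\Lambda=\brak{\p_x}$ and $V=e^{-\eta\Lambda}A$. Then, for $i\ge0$ and $\sigma\in\RR$,
\begin{equation}\label{V}
\norm{\eta^iV}_{H^\sigma L^2_3}\les\norm A_{H^{\sigma-i-1/2}},\qquad\norm V_{L^2L^\infty}\les\norm A_{L^2}.
\end{equation}
Write
\[
g=g^A+h,\qquad g^A=-\big(F(A-V)\big)',\qquad q=r-A_t .
\]
Since $\int g^A=-A$, we need $\int h=0$. The pair $(h,r)$ must solve \eqref{zero} with datum $g_0-g^A|_{t=0}$ and with the sources
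\[
\Hc+a(g^A)'-FV_t+F_t(A-V),\qquad\Sigma+\p_x\big(A\,I[\eta F']\big),\qquad G=-\eta\,\p_x(FV)' .
\]
By \eqref{V} and the assumptions on $F$, these sources are $\les\Rc$ in the norms of Lemma~\ref{lem:data}. The most singular terms are $V''$ and $V_t$ in $L^2\W$, and $\eta V_x'$ in $L^2L^2_3$. They cost $\norm A_{H^{1/2}}$, $\norm{A_t}_{H^{-3/2}}$ and $\norm A_{H^{1/2}}$ respectively. The profile $I[\eta F']$ is bounded in $W^{1,\infty}E$. We also have
\[
\norm{g^A}_{L^2\W}\les\norm A_{L^2},\qquad\int\eta^ig^A=-A\int\eta^iF'-i\int\eta^{i-1}FV\quad(i=1,2).
\]
Lemma~\ref{lem:data} therefore defines $(g,q)$ and, with $j_2=\int\eta^2g$, gives
\begin{equation}\label{gbd}
\norm h_{L^\infty_TL^2\W}+\norm{g'}_{L^2_TL^2\W}+\norm{(j,j_2)}_{L^2_TH^{1/2}}+\norm j_{L^\infty_TH^{-1/2}}\les\Rc .
\end{equation}
Letting $\eta\to\infty$ in the equation for $g$ shows that $q=j_x-A_t$.

\subsubsection{The forcing is slow}

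Let $\Gamma=I[g]+A=-\int_\eta^\infty g$, so that $j=-\int\Gamma$. Subtracting from the equation for $g$ its limit at infinity, we get
\begin{equation}\label{Gam}
\Gamma_t=\p_x\int_\eta^\infty\eta g+ag'+\Hc+\Sigma+q(F-1).
\end{equation}
We cannot integrate \eqref{Gam} in $\eta$ directly, because $g'$ and $\Hc$ need not be integrable near the wall. We use instead
\[
j^\sharp=-\int(1-e^{-\eta\Lambda})\Gamma,\qquad\bar A=\int(1-F),\qquad J=j^\sharp+\bar AA .
\]
The function $\bar A$ is real, and it is bounded in $L^\infty_TW^{2,\infty}$, with $\bar A_t\in L^\infty$. For each frequency, $|\hat\Gamma|\le|\hat A|+\eta^{1/2}\norm{\hat g}_{L^2_\eta}$. Hence
\begin{equation}\label{jsharp}
\norm{j-j^\sharp}_{L^2_TH^{3/2}}\les\norm A_{L^2_TH^{1/2}}+\norm g_{L^2_TL^2L^2}\les\Rc .
\end{equation}
Next we integrate \eqref{Gam} against $1-e^{-\eta\Lambda}$ and estimate each term in $H^{-1/2}$.
\begin{itemize}
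\item The first term gives $\p_xj_2$, with an error bounded in $L^2$ by $C\norm g_{L^2L^2_2}$.
\item The terms $ag'+\Hc$ are bounded by their norm in $L^2\W$, since $\norm{(1-e^{-\eta\brak\xi})/m}_{L^2_\eta}\les\brak\xi^{1/2}$.
\item The term $\Sigma$ is bounded by $\norm\Sigma_{H^{-1/2}E}$, since $\norm\Sigma_{L^1_\eta}\les\norm\Sigma_E$ when $\Sigma(\infty)=0$.
\item The last term gives $-q\bar A$, with an error bounded by $C\norm{q(F-1)}_{H^{-3/2}H^1}\les\norm q_{H^{-3/2}}$.
\end{itemize}
Thus $j^\sharp_t-\bar Aq$ is $\les\Rc$ in $L^2_TH^{-1/2}$. The rough term $\bar Aq$ cancels in $J_t$, because $q+A_t=j_x$:
\[
J_t=(j_t^\sharp-\bar Aq)+\bar Aj_x+\bar A_tA .
\]
Since $\norm{J|_{t=0}}_{L^2}\les\Rc_0$, we conclude that
\begin{equation}\label{J}
\norm J_{L^2_TH^{1/2}}+\norm{J_t}_{L^2_TH^{-1/2}}+\norm J_{L^\infty_TH^{-1/2}}\les\Rc .
\end{equation}

\subsubsection{The normal form and the fixed point}

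Define $\tilde A$ by $\tilde A|_{t=0}=A_0$ and
\begin{equation}\label{At}
\tilde A_t+\bar A\tilde A_x+\p_x|\p_x|\tilde A=j_x+\bar AA_x .
\end{equation}
Since $q=j_x-A_t$, the identity $\tilde A=A$ is equivalent to $q=\p_x|\p_x|A$. The right side of \eqref{At} equals $J_x+\p_x(j-j^\sharp)-\bar A_xA$. Hence $B=\tilde A-\Lambda^{-1}J$ solves
\[
B_t+\bar AB_x+\p_x|\p_x|B=\p_x\big(1-|\p_x|\Lambda^{-1}\big)J-\Lambda^{-1}J_t-\bar A\,\p_x\Lambda^{-1}J+\p_x(j-j^\sharp)-\bar A_xA .
\]
By \eqref{jsharp} and \eqref{J}, the right side is $\les\Rc$ in $L^2_TH^{1/2}$. The operator $\p_x|\p_x|$ is skew-adjoint, and $\bar A$ is real and bounded in $W^{2,\infty}$. The energy estimate in $H^{1/2}$ therefore bounds $B$, and then $\tilde A$, in $C([0,T];H^{1/2})$. Using \eqref{At} and \eqref{gbd} for the time derivative, we arrive at
\begin{equation}\label{final}
\norm{\tilde A}_{L^\infty_TH^{1/2}}+\norm{\tilde A_t}_{L^\infty_TH^{-3/2}}\les\Rc,\qquad\text{and so}\qquad\norm{\tilde A}_{\mathcal A}\les T^{1/2}\big(\Rc_0+\norm A_{\mathcal A}\big).
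\end{equation}
The map $A\mapsto\tilde A$ is affine, and \eqref{final} with $\Rc_0=0$ shows that it is a contraction if $T_0$ is small. Its fixed point has $\norm A_{\mathcal A}\les\Rc_0$. By \eqref{gbd} and \eqref{final}, it gives a solution of \eqref{lin} with the stated continuity and bound.

Conversely, let $(g,A)$ be a solution with finite $Z$ norm. By \eqref{BO}, $\norm A_{\mathcal A}<\infty$ and $r=j_x\in L^2_TH^{-1/2}$. The uniqueness in Lemma~\ref{lem:data} then shows that $A$ is the fixed point. This completes the proof of Lemma~\ref{lem:main}, and of Theorem~\ref{thm:main}. \qed

\appendix
\section{Stable profiles and shear flows}\label{sec:app}

\subsection{Examples}

Suppose that $\inf F>0$ and that $F'$ has a strict sign on $(0,\infty)$. Since $f'=-\p_y^2u/(\p_yu)^3$, this means that the velocity profile is strictly concave or strictly convex away from the wall. By \eqref{Phi2},
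\[
\Im\Phi_F(c)=-\Im c\int\frac{\eta F'}{|c-\eta|^2}\quad\text{for }\Im c>0,\qquad\Im\Phi_F(c)=-\pi cF'(c)\quad\text{for }c>0 .
\]
Both are nonzero, and $\Phi_F>0$ on $(-\infty,0]$. So these profiles are stable, as are their small perturbations.

For compatible data of large size, take a nonnegative $\alpha\in C_c^\infty(\RR)$ with $\max\alpha<1$. Take also $\varphi\in C_c^\infty([0,\infty))$ with $\varphi(0)=0$, $\varphi'(0)=1$ and $\int\varphi=0$, and set
\[
g_0=-\alpha(\epsilon x)e^{-\eta^2}+b(x)\varphi(\eta),\qquad b=-q_0f_0^3|_{\eta=0}.
\]
Here $q_0$ and $f_0|_{\eta=0}$ do not depend on $b$, and $\norm b_{L^\infty}=O(\epsilon^2)$. For small $\epsilon$, this is a stable element of $\M^s$. Its wall shear $(1-\alpha(\epsilon x))^{-1}$ can be made as large as we wish.

\subsection{Linearization around a shear flow}

\begin{corollary}\label{cor:shear}
Let $U\in C^3([0,\infty))$ satisfy $U(0)=0$, $\inf\p_yU>0$, $\p_yU\to1$ at infinity, and $|\p_y^2U|+|\p_y^3U|\le C\brak y^{-6}$. Let $\eta=U(y)$ and $F=1/\p_yU$, and assume that $\Phi_F$ has no zeros in $\{\Im c\ge0\}$. Then the system
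\begin{gather*}
u_t+Uu_x+v\p_yU-u_{yy}=-\p_x|\p_x|A,\qquad u_x+v_y=0,\\
u|_{y=0}=v|_{y=0}=0,\qquad u|_{y=\infty}=A
\end{gather*}
is globally well-posed, with at most exponential growth, in the norm $\norm{\p_\eta(Fu)}_{H^\sigma\W}+\norm A_{H^{\sigma+1/2}}$, for every $\sigma\in\RR$.
\end{corollary}

\begin{proof}
Let $g=-\p_\eta(Fu)$. Then $v=\p_xI[I[g]]$, and multiplying the equation by $-F$ gives \eqref{lin} with
\[
a=F^{-2},\qquad\Sigma=0,\qquad\Hc=3(\p_y^2U)\,g+F(\p_y^3U)\,I[g].
\]
Since $I[g]=-A-\int_\eta^\infty g$, Hardy's inequality gives $\norm\Hc_\W\le C(\norm g_\W+|A|)$. Lemma~\ref{lem:main} and a Neumann series solve the problem for $\sigma=0$ on a time interval of fixed length, and we iterate. The system commutes with $\Lambda^\sigma$.
\end{proof}

The concave shear flows of \cite[Theorem 1]{GIM} satisfy these hypotheses, by the computation above.

\end{document}
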